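\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Realizations of semisimple Lie algebras\\ in Weyl algebras of minimal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We determine, for every complex semisimple Lie algebra, the least $N$
  such that it embeds in the Weyl algebra $A_N$. For a simple Lie algebra
  with dual Coxeter number $h^\vee$ the answer is $h^\vee-1$. Joseph found
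  this number in 1974 for operators with rational coefficients, and we show
  that the denominators can be removed without adding variables. Thus
  $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ are realized by polynomial differential
  operators in $3$, $8$, $11$, $17$, $29$ variables, where flag varieties
  require $5$, $15$, $16$, $27$, $57$. The proof glues two twisted Ore
  localizations after a change of variables built from the recent
  counterexample to the Jacobian conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and let $A_N$ be the algebra of
differential operators with polynomial coefficients in $N$ variables. Our
goal is to find the least $N$ for which $\g$ is a Lie subalgebra of $A_N$.
Joseph proves in~\cite{J1} that if denominators are allowed, the answer is
$h^\vee-1$, half the dimension of the minimal nilpotent orbit. His
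operators have poles along a hyperplane. Outside type $A$ they generate the
quotient of $U(\g)$ by what is now called the Joseph ideal, and he shows
in~\cite{J2} that this ideal is not induced from any proper subalgebra.

For $A_N$ itself Joseph's number is a lower bound, and classical formulas
attain it in types $A$ and $C$. In the other types polynomial operators
come from the action on the big cell of a flag variety $G/P$, that is, from
induced ideals, see Conze~\cite{Conze}. This leaves the following gap.
\[
  \begin{array}{c|ccccccc}
    & B_r\ (r\geq 3) & D_r\ (r\geq 4) & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
    h^\vee-1 & 2r-2 & 2r-3 & 3 & 8 & 11 & 17 & 29\\
    \min\dim G/P & 2r-1 & 2r-2 & 5 & 15 & 16 & 27 & 57
  \end{array}
\]
Realizations in $h^\vee-1$ variables have been much studied in connection
with minimal representations, see e.g.~\cite{Gelfand,KS,KPW,GKN}, and the
operators in these papers have poles. For the classical types, $E_6$ and
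$E_7$, Goncharov~\cite{Goncharov} and Levasseur, Smith and
Stafford~\cite{LSS} obtain regular differential operators, but on a
singular cone instead of an affine space. We know of no earlier embedding
in $A_N$ with $N$ smaller than the entry in the last row of the table.

In this paper we show that the lower bound is attained in every type. The
poles are removed by a polynomial change of variables that has constant
Jacobian but is not surjective. We construct it from the counterexample to
the Jacobian conjecture announced by Alp\"oge~\cite{Alpoge}. Every property
of that map which we use is verified below.

\subsection{Main results}

The main result is Theorem~\ref{thm:main}: a semisimple Lie algebra whose
simple ideals have dual Coxeter numbers $h_1^\vee,\dots,h_m^\vee$ embeds in
$A_N$ if and only if $N\geq\sum_i(h_i^\vee-1)$.

In Section~\ref{sec:red} we go through Joseph's lower bound and reduce to
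simple Lie algebras not of type $A$ or $C$. We also recall the existence of
the Joseph ideal, which is the only result beyond textbook material that we
quote without proof. In Section~\ref{sec:roots} we choose $n=h^\vee-1$
commuting root vectors $a_1,\dots,a_n$. In Section~\ref{sec:ore} we invert
either $a_1$ or $a_2$. This gives two forms of Joseph's realization, with
poles along two different hyperplanes, and they differ by a twist.
Localizing at commuting root vectors and twisting is a technique of
Mathieu~\cite{Mathieu}. For split simply laced groups the passage between
the two forms appears in~\cite{KS,KPW} as the action of a Weyl group
element.

In Section~\ref{sec:keller} we construct a polynomial map with constant
nonzero Jacobian whose image avoids the intersection of the two
hyperplanes, see Proposition~\ref{prop:keller}. Section~\ref{sec:G2}
contains the resulting formulas for $G_2$. In Section~\ref{sec:main} we
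treat the general case by gluing, as in the theory of twisted differential
operators~\cite{BB}. We also prove a converse: a polynomial map $\Phi$ with
constant nonzero Jacobian extends to a realization with $a_i\mapsto\Phi_i$
only if it avoids this intersection, see Theorem~\ref{thm:extension}. So
realizations of this kind could not exist if the Jacobian conjecture were
true.

\subsection{Notation}

All algebras are over $\C$. We write $\C[x]=\C[x_1,\dots,x_n]$ and
$\partial_i=\partial/\partial x_i$. Let $R_n$ be the algebra of
differential operators with coefficients in $\C(x)$. For $0\neq f\in\C[x]$
let $A_n[f^{-1}]\subset R_n$ be the subalgebra of operators with
coefficients in $\C[x][f^{-1}]$. The algebras $A_n$ and $R_n$ are simple
noetherian domains. The quotient division ring of a noetherian domain $B$
is denoted by $\Frac B$.

We write $\GK$ for Gelfand--Kirillov dimension. It does not increase on
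passing to a subalgebra, $\GK A_N=2N$, and $\GK U(\rr)=\dim\rr$ for a
finite dimensional Lie algebra $\rr$, see~\cite{KL}.

For $\g$ simple let $\h$ be a Cartan subalgebra, $\Delta$ the root system,
$Q$ the root lattice and $\g_\gamma$ the root spaces. Coroots are regarded
as elements of $\h$. If there is only one root length, all roots are called
long. For a long root $\theta$ and a root $\gamma\neq\pm\theta$ we have
$\pair\gamma\theta\in\{0,\pm1\}$. Set
\[
  \Delta_\theta=\{\gamma\in\Delta\mid\pair\gamma\theta=1\}.
\]
When $\theta$ is the highest root, the sum of $\pair\gamma\theta$ over the
positive roots $\gamma$ is $2+|\Delta_\theta|$, and by the definition of
$h^\vee$ it is $2h^\vee-2$. All long roots are conjugate, so
$|\Delta_\theta|=2h^\vee-4$ for every long root. Whenever a simple Lie
algebra is fixed we put
\[
  n=h^\vee-1.
\]

\subsection{Basic definitions}

\begin{defn}
  A realization of a Lie algebra $\g$ of rank $N$ is an injective Lie
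  algebra homomorphism $\g\to A_N$.
\end{defn}

The map $\gamma\mapsto\theta-\gamma$ is an involution of $\Delta_\theta$.
It has no fixed points because $\theta/2$ is not a root.

\begin{defn}
  A polarization at a long root $\theta$ is a set of roots consisting of
  $\theta$ and one element from each pair
  $\{\gamma,\theta-\gamma\}\subset\Delta_\theta$.
\end{defn}

Note that a polarization has $n$ elements.

\begin{defn}
  Let $\omega=\sum_i f_i\,dx_i$ be a closed rational $1$-form. The twist
  $\tau_\omega$ is the automorphism of $R_n$ which fixes $\C(x)$ and sends
  $\partial_i$ to $\partial_i+f_i$.
\end{defn}

We have $\tau_\omega(\xi)=\xi+\omega(\xi)$ for every vector field $\xi$,
and $\tau_\omega\tau_{\omega'}=\tau_{\omega+\omega'}$. If $\omega$ is
regular where $f\neq0$, then $\tau_\omega$ preserves $A_n[f^{-1}]$. For
$\omega=c\,df/f$ with $c\in\C$ the twist is the formal conjugation
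$u\mapsto f^{-c}uf^c$ used in~\cite{Mathieu}.

\begin{defn}
  A Keller map is a polynomial map
  $\Phi=(\Phi_1,\dots,\Phi_n):\C^n\to\C^n$ whose Jacobian determinant is a
  nonzero constant. We denote by $\xi_1,\dots,\xi_n$ the vector fields with
  $\xi_i(\Phi_k)=\delta_{ik}$.
\end{defn}

The $\xi_i$ commute and form a $\C[x]$-basis of the polynomial vector
fields. Hence there is an injective endomorphism $\Phi^*$ of $R_n$ with
$x_i\mapsto\Phi_i$ and $\partial_i\mapsto\xi_i$. It maps $A_n[x_k^{-1}]$
into $A_n[\Phi_k^{-1}]$. Evaluating on the generators we see that
\begin{equation}\label{eq:natural}
  \Phi^*\circ\tau_\omega=\tau_{\Phi^*\omega}\circ\Phi^* .
\end{equation}

\section{Reductions}\label{sec:red}

The first two results are due to Joseph~\cite{J1}. We give proofs since the
formulas are needed later.

Let $\g$ be simple and let $\{\theta,\gamma_2,\dots,\gamma_n\}$ be a
polarization at a long root $\theta$. Choose nonzero $a_1\in\g_\theta$ and
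$a_i\in\g_{\gamma_i}$ for $i\geq2$. Define $b_i\in\g_{\theta-\gamma_i}$ by
$[b_i,a_i]=a_1$, and set $h=\theta^\vee$. A sum of two elements of
$\Delta_\theta\cup\{\theta\}$ has value at least $2$ on $h$, so it is a
root only if it equals $\theta$. Therefore $h,a_1,\dots,a_n,b_2,\dots,b_n$
span a Lie subalgebra $\rr$ of dimension $2n$, and the only nonzero
brackets among them are
\[
  [b_i,a_i]=a_1,\quad [h,a_1]=2a_1,\quad [h,a_i]=a_i,\quad [h,b_i]=b_i
  \qquad(i\geq2).
\]

\begin{lemma}\label{lemma:j}
  Suppose $\g$ is a Lie subalgebra of a division algebra $K$. There is an
  embedding $j:R_n\to K$ such that
  \[
    j(x_i)=a_i\ \ (i\geq 1),\qquad j(x_1\partial_i)=b_i\ \ (i\geq2),\qquad
    j\Big(2x_1\partial_1+\sum_{i\geq2}x_i\partial_i\Big)=h.
  \]
  The subalgebra of $K$ generated by $\rr$ lies in $j(A_n)$ and is
  isomorphic to $U(\rr)$.
\end{lemma}
\begin{proof}
  For $i\geq2$ put $d_i=a_1^{-1}b_i$. These elements commute with each
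  other, $[d_i,a_k]=\delta_{ik}$ for all $k$, and $[h,d_i]=-d_i$. It
  follows that $h'=h-\sum_{i\geq2}a_id_i$ commutes with $a_i$ and $d_i$ for
  $i\geq2$, while $[h',a_1]=2a_1$. Put $d_1=\frac12a_1^{-1}h'$. Then
  $x_i\mapsto a_i$, $\partial_i\mapsto d_i$ defines a homomorphism
  $j:A_n\to K$. It is injective because $A_n$ is simple, so it extends to
  $\Frac A_n\supset R_n$.

  Let $\zeta_i$ be the symbol of $\partial_i$. The $2n$ operators in the
  statement have principal symbols $x_i$, $x_1\zeta_i$ and
  $2x_1\zeta_1+\sum_{i\geq2}x_i\zeta_i$. These generate the field
  $\C(x,\zeta)$, so they are algebraically independent. Hence the ordered
  monomials in our basis of $\rr$ are linearly independent in $K$.
\end{proof}

\begin{prop}\label{prop:lower}
  Let $\g$ be semisimple and let $h_1^\vee,\dots,h_m^\vee$ be the dual
  Coxeter numbers of its simple ideals. If $\g$ has a realization of rank
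  $N$, then $N\geq\sum_i(h_i^\vee-1)$.
\end{prop}
\begin{proof}
  Put $n_i=h_i^\vee-1$ and apply Lemma~\ref{lemma:j} to each simple ideal,
  with $K=\Frac A_N$. The resulting embeddings have commuting images, so
  they define a homomorphism $A_{n_1}\otimes\dots\otimes A_{n_m}\to K$. Its
  source is simple, so it is injective. It maps the subalgebra
  $U(\rr_1)\otimes\dots\otimes U(\rr_m)$ into $A_N$. Comparing
  Gelfand--Kirillov dimensions gives $\sum_i2n_i\leq2N$.
\end{proof}

\begin{prop}\label{prop:AC}
  A simple Lie algebra of type $A_r$ or $C_r$ has a realization of rank
  $r=h^\vee-1$.
\end{prop}
\begin{proof}
  The vector fields $\partial_i$, $x_i\partial_k$ and
  $x_i\sum_lx_l\partial_l$ span $\mathfrak{sl}_{r+1}$. The operators
  $x_ix_k$, $\partial_i\partial_k$ and $x_i\partial_k+\frac12\delta_{ik}$
  span $\mathfrak{sp}_{2r}$.
\end{proof}

\begin{thm}\label{thm:joseph}
  Let $\g$ be simple and not of type $A$. There is a two-sided ideal $J$ of
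  $U(\g)$ such that $U(\g)/J$ is a domain of Gelfand--Kirillov dimension
  $2h^\vee-2$.
\end{thm}
\begin{proof}
  Joseph~\cite{J2} constructs a completely prime ideal $J$ whose associated
  variety is the closure of the minimal nilpotent orbit. The dimension of
  this variety equals $\GK U(\g)/J$ by~\cite{KL}, and it equals $2h^\vee-2$
  by~\cite{Wang}.
\end{proof}

Since $A_N\otimes A_{N'}\cong A_{N+N'}$, it remains to construct a
realization of rank $n$ for the Lie algebras in the table of the
introduction. \emph{Until Theorem~\ref{thm:main} we assume that $\g$ is one
of these.} In particular $n\geq3$. We set $B=U(\g)/J$ and $K=\Frac B$. As
$\g$ is simple and $B\neq\C$, the map $\g\to B$ is injective.

\section{A set of commuting roots}\label{sec:roots}

Let $\theta_1$ be the highest root. The extended Dynkin diagrams show that,
in the types under consideration, exactly one simple root $\alpha$ is not
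orthogonal to $\theta_1$, that $\alpha$ is long, and that
$\pair{\alpha}{\theta_1}=1$. Hence $\theta_2=\theta_1-\alpha$ is a long
root and
\[
  \theta_2^\vee=\theta_1^\vee-\alpha^\vee,\qquad
  \pair{\theta_1}{\theta_2}=\pair{\theta_2}{\theta_1}=1.
\]
Define
\[
  \Sigma=\{\gamma\in\Delta\mid
  \pair{\gamma}{\theta_1}\geq1,\ \pair{\gamma}{\theta_2}\geq1\}.
\]
Let $\g(k)$ be the eigenspace of $\ad(\theta_1^\vee+\theta_2^\vee)$ for the
eigenvalue $k$.

\begin{lemma}\label{lemma:roots}
  \begin{enumerate}
  \item $\Sigma$ is a polarization both at $\theta_1$ and at $\theta_2$.
  \item We have $\g(k)=0$ for $|k|>3$. The roots of $\g(3)$ are $\theta_1$
    and $\theta_2$, and the roots of $\g(2)$ are the other elements of
    $\Sigma$.
  \item $\g(2)=[\g(1),\g(1)]$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We have $\theta_1\in\Sigma\subset\{\theta_1\}\cup\Delta_{\theta_1}$. For
  $\gamma\in\Delta_{\theta_1}$ the integers $\pair{\gamma}{\theta_2}$ and
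  $\pair{\theta_1-\gamma}{\theta_2}$ have sum $1$, so exactly one of them
  is positive. Thus $\Sigma$ is a polarization at $\theta_1$, and the same
  argument applies to $\theta_2$.

  For a root $\gamma$ consider the pair
  $(\pair{\gamma}{\theta_1},\pair{\gamma}{\theta_2})$. It is $(2,1)$ for
  $\theta_1$ and $(1,2)$ for $\theta_2$. For any other root both entries
  are at most $1$. This proves the second claim.

  The element $\theta_1^\vee+\theta_2^\vee=2\theta_1^\vee-\alpha^\vee$
  takes the value $0$ on $\alpha$ and the value
  $-\pair{\beta}{\alpha}\in\{0,1\}$ on every other simple root $\beta$. So
  the grading is the standard one attached to a parabolic subalgebra, and
  its positive part is generated by $\g(1)$.
\end{proof}

We fix root vectors $a_1,\dots,a_n$ for the roots in $\Sigma$, with
$a_1\in\g_{\theta_1}$ and $a_2\in\g_{\theta_2}$. They commute, and
$a_3,\dots,a_n$ is a basis of $\g(2)$.

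\section{Ore localization and twists}\label{sec:ore}

For a root vector $a$ let $B[a^{-1}]$ be the subalgebra of $K$ generated by
$B$ and $a^{-1}$. Since $\ad a$ is locally nilpotent on $B$, we have the
finite expansion $ua^{-1}=\sum_{k\geq0}a^{-k-1}(\ad a)^k(u)$ for $u\in B$.
So $B[a^{-1}]=\bigcup_{m\geq0}a^{-m}B$ is the Ore localization of $B$ at
the powers of $a$. We compute it with the following well known form of
Taylor's formula.

\begin{lemma}\label{lemma:taylor}
  Let $D_1,\dots,D_m$ be commuting locally nilpotent derivations of an
  algebra $C$, with joint kernel $C_0$. Let $s_1,\dots,s_m\in C$ be
  commuting elements with $D_i(s_k)=\delta_{ik}$. Then the monomials in
  $s_1,\dots,s_m$ form a basis of $C$ as a left $C_0$-module.
\end{lemma}
\begin{proof}
  Suppose $m=1$ and omit the index. If $D^{k+1}(u)=0$, then
  $u_k=D^k(u)/k!$ lies in $C_0$ and $D^k(u-u_ks^k)=0$. By induction on $k$
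  the powers of $s$ span $C$. Applying $D^k$ to a relation
  $\sum_{i\leq k}u_is^i=0$ with $u_i\in C_0$ gives $u_k=0$, so they are
  independent. For general $m$ apply this to $D_m$, and apply the induction
  hypothesis to $\ker D_m$.
\end{proof}

The next proposition recovers Joseph's realization~\cite{J1,J2}.

\begin{prop}\label{prop:local}
  For $k=1,2$ there is an embedding $j_k:R_n\to K$ such that
  $j_k(x_i)=a_i$ for all $i$ and $j_k(A_n[x_k^{-1}])=B[a_k^{-1}]$.
\end{prop}
\begin{proof}
  We only use that $\Sigma$ is a polarization at $\theta_k$, so it suffices
  to treat $k=1$. Let $j_1=j$, $\rr$, $h$, $b_i$ and $d_i=j(\partial_i)$ be
  as in Lemma~\ref{lemma:j} for $\theta=\theta_1$. Put $C=B[a_1^{-1}]$.
  This algebra contains all the $d_i$.

  The derivations $\ad a_i$ and $\ad b_i$ are nilpotent on $\g$ and kill
  $a_1^{-1}$, so they are locally nilpotent on $C$. Let $Z$ be the
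  centralizer of $a_1,\dots,a_n$ in $C$. By Lemma~\ref{lemma:taylor} with
  $D_i=-\ad a_i$, the monomials in $d_1,\dots,d_n$ form a basis of $C$ over
  $Z$. For $i\geq2$ the derivation $\ad d_i$ preserves $Z$. It is locally
  nilpotent there, because $(\ad d_i)^m(z)=a_1^{-m}(\ad b_i)^m(z)$ for
  $z\in Z$. We apply Lemma~\ref{lemma:taylor} again, now to $Z$, the
  derivations $\ad d_2,\dots,\ad d_n$ and the elements $a_2,\dots,a_n$. We
  find that the monomials
  \begin{equation}\label{eq:basis}
    a_2^{l_2}\cdots a_n^{l_n}\,d_1^{m_1}\cdots d_n^{m_n}
  \end{equation}
  form a basis of $C$ as a left module over the centralizer $Z'$ of
  $a_1,\dots,a_n,b_2,\dots,b_n$ in $C$. The same monomials form a basis of
  $j(A_n[x_1^{-1}])$ over $\C[a_1^{\pm1}]$. So we must show that
  $Z'=\C[a_1^{\pm1}]$.

  The algebra $C$ is a sum of weight spaces for $\ad\h$ with weights in
  $Q$, and $Z'$ is stable under $\ad\h$. Let $z\in Z'$ be a nonzero weight
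  vector. After multiplying by a power of $a_1$ we may assume $z\in B$. Let
  $\mu$ be its weight and put $e=\pair{\mu}{\theta_1}$. Then $[h,z]=ez$, so
  $\C z+\rr$ is a Lie subalgebra of $B$.

  Suppose that $z$ and $a_1$ are algebraically independent. By the
  basis~\eqref{eq:basis} the sum $\sum_{m\geq0}z^mj(A_n)$ is then direct.
  With Lemma~\ref{lemma:j} this shows that $\C z+\rr$ has dimension $2n+1$
  and that its enveloping algebra embeds in $B$. This contradicts
  $\GK B=2n$.

  So the field $\C(z,a_1)$ has transcendence degree at most one. For
  $c=z^2a_1^{-e}$ there is therefore a relation $\sum_ip_i(c)a_1^i=0$ with
  polynomials $p_i$, not all zero. Since $[h,c]=0$, the $i$-th term lies in
  the eigenspace of $\ad h$ for the eigenvalue $2i$. Hence $p_i(c)=0$ for
  all $i$, and so $c\in\C^*$. Comparing weights gives $2\mu=e\theta_1$.
  Every root belongs to a basis of $Q$, so $e$ is even. Now
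  $(za_1^{-e/2})^2=c$, and therefore $z\in\C a_1^{e/2}$.
\end{proof}

\begin{prop}\label{prop:twist}
  There are injective homomorphisms $\rho_k:B\to A_n[x_k^{-1}]$, $k=1,2$,
  and a closed $1$-form $\omega$ with coefficients in
  $\C[x][(x_1x_2)^{-1}]$ such that
  \[
    \rho_1(a_i)=\rho_2(a_i)=x_i\quad\text{for all $i$},\qquad
    \rho_2=\tau_\omega\circ\rho_1.
  \]
\end{prop}
\begin{proof}
  Let $\rho_k$ be the restriction of $j_k^{-1}$ to $B$. By
  Proposition~\ref{prop:local} both $j_1$ and $j_2$ map
  $A_n[(x_1x_2)^{-1}]$ onto the subalgebra of $K$ generated by $B$,
  $a_1^{-1}$ and $a_2^{-1}$. So $\sigma=j_2^{-1}j_1$ is an automorphism of
  $A_n[(x_1x_2)^{-1}]$. It fixes each $x_i$, and $\rho_2=\sigma\rho_1$.

  The operator $f_i=\sigma(\partial_i)-\partial_i$ commutes with
  $x_1,\dots,x_n$, so it is a function. The relation
  $[\sigma(\partial_i),\sigma(\partial_l)]=0$ says that
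  $\partial_i(f_l)=\partial_l(f_i)$. Thus $\omega=\sum_if_i\,dx_i$ is
  closed, and $\sigma$ is the restriction of $\tau_\omega$.
\end{proof}

The sets $x_1\neq0$ and $x_2\neq0$ cover everything except the subspace
$x_1=x_2=0$. Our next task is to find a Keller map that avoids this
subspace.

\section{A Keller map omitting a line}\label{sec:keller}

Let $x,y,z$ be coordinates on $\C^3$. Put $u=1+xy$ and
$w=u^2z+y^2(4+3xy)$. The map of~\cite{Alpoge} is
\[
  F(x,y,z)=\big(uw,\ y+3xw,\ 2x-3x^2y-x^3z\big).
\]
For $p\in\C^3$ define
\[
  c_p(T)=p_3T^3-2T^2+p_2T-2p_1 .
\]
The description of the fibres of $F$ by a cubic equation, and the fact that
$F$ omits a curve, circulated soon after the announcement and are not due
to us. They are Lemma~\ref{lemma:F} and the first part of
Lemma~\ref{lemma:curves}.

\begin{lemma}\label{lemma:F}
  The Jacobian determinant of $F$ is $-2$. For $p\in\C^3$ the points of
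  $F^{-1}(p)$ with $x\neq0$ correspond bijectively to the simple roots $t$
  of $c_p$. The point corresponding to $t$ is
  \[
    x=1/s,\qquad y=t-s,\qquad z=2s^2-3ys-p_3s^3,
    \qquad\text{where } s=c_p'(t)/2 .
  \]
  On the plane $x=0$ we have $F(0,y,z)=(z+4y^2,y,0)$.
\end{lemma}
\begin{proof}
  The functions $s=1/x$, $t=y+1/x$ and $r=2x-3x^2y-x^3z$ identify the open
  set $x\neq0$ with $\C^*\times\C^2$. This change of coordinates is
  triangular and has Jacobian determinant $x$. We have $u=t/s$ and
  $x^2z=5-3u-rs$, so
  \[
    x^2w=u^2(5-3u-rs)+(u-1)^2(1+3u)=1+u-rsu^2 .
  \]
  Thus $w=s(s+t-rt^2)$ and
  \[
    F=(t^2+st-rt^3,\ 4t+2s-3rt^2,\ r).
  \]
  The Jacobian determinant with respect to $(s,t,r)$ is
  $t(4-6rt)-2(2t+s-3rt^2)=-2s$. So with respect to $(x,y,z)$ it is $-2$.

  The last two components of the equation $F=p$ say that $r=p_3$ and
  $2s=c_p'(t)$. After these substitutions the first component says that
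  $c_p(t)=0$. The condition $s\neq0$ means that the root $t$ is simple. The
  formula on the plane $x=0$ is immediate.
\end{proof}

Consider the curve and the line
\[
  \Gamma=\Big\{\Big(\frac{t^2}{3},\,2t,\,\frac{2}{3t}\Big)\ \Big|\ t\in\C^*\Big\},
  \qquad
  \ell=\{p\in\C^3\mid p_1+p_3=1,\ p_2+3p_3=4\}.
\]

\begin{lemma}\label{lemma:curves}
  We have $F^{-1}(\Gamma)=\emptyset$, and $F^{-1}(\ell)$ is the curve
  \[
    \Gamma'=\Big\{\Big(\frac{4-2v}{3v^2},\ 1+\frac{3v}{2},\
    -\frac98v^2(v^2+4v+2)\Big)\ \Big|\ v\in\C^*\Big\}.
  \]
\end{lemma}
\begin{proof}
  We use Lemma~\ref{lemma:F}. Note that a point with $p_3\neq0$ has no
  preimage in the plane $x=0$. For $p\in\Gamma$ we have $p_3\neq0$ and
  $c_p=\frac{2}{3t}(T-t)^3$, which proves the first claim.

  The points of $\ell$ are $p=(\frac{1+v}{3},2+v,\frac{2-v}{3})$ with
  $v\in\C$, and for these
  \[
    c_p=(T-1)^2(p_3T-2p_1).
  \]
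  If $v=0$, then $p\in\Gamma$. If $v\neq0,2$, the only simple root is
  $t=2(1+v)/(2-v)$. Then $s=\frac12p_3(t-1)^2=3v^2/(4-2v)$, and the
  formulas of Lemma~\ref{lemma:F} give the point of $\Gamma'$ with
  parameter $v$. If $v=2$, then $p=(1,4,0)$ and $c_p$ has no simple root.
  The only preimage is then $(0,4,-63)$, which is the point of $\Gamma'$
  with parameter $2$.
\end{proof}

Both $\Gamma$ and $\Gamma'$ are copies of $\C^*$. We move one onto the
other and apply $F$ twice.

\begin{prop}\label{prop:keller}
  For every $n\geq3$ there is a Keller map $\Phi:\C^n\to\C^n$ such that
  $\Phi_1$ and $\Phi_2$ have no common zero.
\end{prop}
\begin{proof}
  Let $\Gamma_0=\{(v,v^{-1},0)\mid v\in\C^*\}$. The polynomial automorphism
  \[
    \psi(p)=\big(p_2,\ \tfrac34p_3,\ 12p_1-p_2^2\big)
  \]
  maps $\Gamma$ onto $\Gamma_0$. Define $\psi'(x,y,z)=(V,M,X)$ by
  \begin{align*}
    V&=\tfrac23(y-1),\\
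    M&=z+\tfrac98V^2(V^2+4V+2)+\tfrac14(3Vx+2),\\
    X&=x-\tfrac13(4M^2-2M).
  \end{align*}
  We can solve polynomially for $y$, then $x$, then $z$, so $\psi'$ is an
  automorphism. At the point of $\Gamma'$ with parameter $v$ we get $V=v$,
  $M=v^{-1}$ and $X=0$. Thus $\psi'$ maps $\Gamma'$ onto $\Gamma_0$.

  The composition $G=F\circ(\psi')^{-1}\circ\psi\circ F$ is a Keller map.
  If $G(q)\in\ell$, then $(\psi')^{-1}\psi F(q)\in\Gamma'$ and hence
  $F(q)\in\Gamma$. By Lemma~\ref{lemma:curves} this is impossible. So,
  writing $G$ in the variables $x_1,x_2,x_3$, we may take
  \[
    \Phi=(G_1+G_3-1,\ G_2+3G_3-4,\ G_3,\ x_4,\dots,x_n).\qedhere
  \]
\end{proof}

\section{An example in type $G_2$}\label{sec:G2}

Before the general proof we carry out the construction by hand in the
smallest case, where $n=3$. Nothing in Section~\ref{sec:main} depends on
it.

Let the indices $s$ and $l$ refer to the short and the long simple root. We
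start from the operators
\begin{align*}
  e_s&=x_2\partial_3-\frac{x_3^2}{x_1}, &
  f_s&=x_1\partial_3^2+3x_3\partial_2,\\
  e_l&=x_1\partial_2, &
  f_l&=x_2\partial_1+\frac{x_3^3}{3x_1^2}.
\end{align*}
They are a form of the known realization with poles, compare
\cite{J1,Gelfand}. Let us check the relations. We have
$[e_s,f_l]=[e_l,f_s]=0$ and
\[
  h_s=[e_s,f_s]=3x_2\partial_2+x_3\partial_3+2,\qquad
  h_l=[e_l,f_l]=x_1\partial_1-x_2\partial_2 .
\]
These act on the four generators through the Cartan matrix of $G_2$. Next,
\[
  [e_l,e_s]=x_1\partial_3,\quad [e_s,x_1\partial_3]=2x_3,\quad
  [e_s,x_3]=x_2,\quad [e_l,x_2]=x_1,
\]
so $(\ad e_l)^2e_s=(\ad e_s)^4e_l=0$. By the usual $\mathfrak{sl}_2$
computation, $(\ad f_l)^2f_s$ and $(\ad f_s)^4f_l$ commute with $e_s$ and
$e_l$. By the last display they then commute with
$x_1,x_2,x_3,\partial_2,\partial_3$, so they lie in $\C[x_1^{\pm1}]$ and
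commute with $h_s$. But their $h_s$-weights are $4$ and $-5$, so they
vanish. Hence all the Serre relations hold.

The twist by $\omega=d\big(x_3^3/(3x_1x_2)\big)$ moves the poles to the
hyperplane $x_2=0$:
\begin{align*}
  \tau_\omega(e_s)&=x_2\partial_3, &
  \tau_\omega(f_s)&=x_1\partial_3^2+3x_3\partial_2
    +\frac{2x_3^2\partial_3+2x_3}{x_2},\\
  \tau_\omega(e_l)&=x_1\partial_2-\frac{x_3^3}{3x_2^2}, &
  \tau_\omega(f_l)&=x_2\partial_1 .
\end{align*}
Take $\Phi$ from Proposition~\ref{prop:keller}. By the Nullstellensatz
there are polynomials $g_1,g_2$ with $g_1\Phi_2-g_2\Phi_1=\Phi_3^3/3$. For
$\omega_k=d(g_k/\Phi_k)$ we get $\Phi^*\omega=\omega_1-\omega_2$, so
$\tau_{\omega_1}\Phi^*=\tau_{\omega_2}\Phi^*\tau_\omega$
by~\eqref{eq:natural}. This homomorphism sends the generators to
\begin{align*}
  e_s&\mapsto\Phi_2\xi_3+\xi_3(g_2),\\
  e_l&\mapsto\Phi_1\xi_2+\xi_2(g_1),\\
  f_l&\mapsto\Phi_2\xi_1+\xi_1(g_2),\\
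  f_s&\mapsto\Phi_1\xi_3^2+2\xi_3(g_1)\xi_3+3\Phi_3\xi_2+\xi_3^2(g_1)
    +\frac{\xi_3(g_1)^2+3\Phi_3\xi_2(g_1)}{\Phi_1}.
\end{align*}
The last fraction is a polynomial. Indeed, $\xi_2$ and $\xi_3$ induce
derivations of $\C[x]/(\Phi_1)$. In this ring $g_1=\Phi_3^3/(3\Phi_2)$, so
the numerator becomes $\Phi_3^4/\Phi_2^2-\Phi_3^4/\Phi_2^2=0$. We have
obtained a realization of $G_2$ of rank $3$.

\section{Realizations of minimal rank}\label{sec:main}

We return to the notation of Sections~\ref{sec:roots} and~\ref{sec:ore}.
In general we do not need to know the form $\omega$, because of the
following lemma.

\begin{lemma}\label{lemma:split}
  Let $\Phi_1,\Phi_2\in\C[x]$ be nonzero polynomials with no common zero.
  Let $\eta$ be a closed $1$-form with coefficients in
  $\C[x][(\Phi_1\Phi_2)^{-1}]$. Then $\eta=\omega_1-\omega_2$, where
  $\omega_k$ is closed and has coefficients in $\C[x][\Phi_k^{-1}]$.
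\end{lemma}
\begin{proof}
  Choose $m$ such that $(\Phi_1\Phi_2)^m\eta$ is polynomial, and choose
  $p_1,p_2\in\C[x]$ with $p_1\Phi_1^m+p_2\Phi_2^m=1$. Put
  $\eta_1=p_2\Phi_2^m\eta$ and $\eta_2=-p_1\Phi_1^m\eta$. Then $\eta_k$ has
  coefficients in $\C[x][\Phi_k^{-1}]$ and $\eta=\eta_1-\eta_2$. The closed
  $2$-form $d\eta_1=d\eta_2$ is regular at every point of $\C^n$. By the
  polynomial Poincar\'e lemma it equals $d\beta$ for a polynomial $1$-form
  $\beta$. Take $\omega_k=\eta_k-\beta$.
\end{proof}

\begin{lemma}\label{lemma:order}
  Let $\Phi$ be a Keller map and let $P\in A_n$. If $P$ is killed by every
  product of $m+1$ of the derivations $\ad\Phi_i$, then $P$ has order at
  most $m$.
\end{lemma}
\begin{proof}
  The monomials in $\xi_1,\dots,\xi_n$ form a basis of $A_n$ as a left
  $\C[x]$-module. In this basis $-\ad\Phi_i$ is formal differentiation with
  respect to $\xi_i$. So only monomials of degree at most $m$ occur in $P$.
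\end{proof}

\begin{thm}\label{thm:extension}
  Let $\g$ be simple and not of type $A$ or $C$, let $n=h^\vee-1$, and let
  $\Phi:\C^n\to\C^n$ be a Keller map. The following are equivalent.
  \begin{enumerate}
  \item $\Phi_1$ and $\Phi_2$ have no common zero.
  \item There is an injective algebra homomorphism $\rho:U(\g)/J\to A_n$
    with $\rho(a_i)=\Phi_i$ for all $i$.
  \item There is a realization $\rho:\g\to A_n$ with $\rho(a_i)=\Phi_i$ for
    all $i$.
  \end{enumerate}
  Every such realization consists of operators of order at most three.
\end{thm}
\begin{proof}
  Assume 1. Take $\rho_1$, $\rho_2$ and $\omega$ from
  Proposition~\ref{prop:twist}, and write $\Phi^*\omega=\omega_1-\omega_2$
  as in Lemma~\ref{lemma:split}. By~\eqref{eq:natural},
  \[
    \tau_{\omega_2}\Phi^*\rho_2
    =\tau_{\omega_2}\Phi^*\tau_\omega\rho_1
    =\tau_{\omega_2+\Phi^*\omega}\Phi^*\rho_1
    =\tau_{\omega_1}\Phi^*\rho_1 .
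  \]
  Call this homomorphism $\rho:B\to R_n$. It is a composition of injective
  maps, and it sends $a_i$ to $\Phi_i$. The expression on the right shows
  that its image lies in $A_n[\Phi_1^{-1}]$, and the expression on the left
  shows that it lies in $A_n[\Phi_2^{-1}]$. So the coefficients of every
  operator in $\rho(B)$ are regular on all of $\C^n$. They are therefore
  polynomials, and 2 holds. Restricting to $\g$ we see that 2 implies 3.

  Assume 3 and let $I$ be the ideal of $\C[x]$ generated by $\Phi_1$ and
  $\Phi_2$. Let $u\in\g(1)$. By Lemma~\ref{lemma:roots} each $[u,a_i]$ lies
  in $\C a_1+\C a_2$, so
  \[
    X_u=\sum_i\rho([u,a_i])\,\xi_i
  \]
  is a vector field with coefficients in $I$. The operator
  $f_u=\rho(u)-X_u$ commutes with all $\Phi_i$, so it is a polynomial by
  Lemma~\ref{lemma:order}. For $u,u'\in\g(1)$ we apply $\rho([u,u'])$ to
  the constant function $1$ and get
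  \[
    \rho([u,u'])(1)=X_u(f_{u'})-X_{u'}(f_u)\in I .
  \]
  Since $a_3\in\g(2)=[\g(1),\g(1)]$, it follows that $\Phi_3\in I$. The
  derivation $\xi_3$ kills $\Phi_1$ and $\Phi_2$, so it preserves $I$.
  Hence $1=\xi_3(\Phi_3)\in I$, which proves 1.

  Finally, each $a_i$ has degree at least $2$ and all degrees in $\g$ lie
  between $-3$ and $3$. So any product of four of the $\ad a_i$ kills $\g$,
  and the last claim follows from Lemma~\ref{lemma:order}.
\end{proof}

\begin{thm}\label{thm:main}
  Let $\g$ be a complex semisimple Lie algebra and let
  $h_1^\vee,\dots,h_m^\vee$ be the dual Coxeter numbers of its simple
  ideals. Then $\g$ embeds in the Weyl algebra $A_N$ if and only if
  \[
    N\geq\sum_{i=1}^m(h_i^\vee-1).
  \]
  In that case there is an embedding by operators of order at most three.
\end{thm}
\begin{proof}
  The condition is necessary by Proposition~\ref{prop:lower}. Conversely,
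  the $i$-th simple ideal has a realization of rank $h_i^\vee-1$ by
  operators of order at most three. In types $A$ and $C$ this is
  Proposition~\ref{prop:AC}. In the other types $h_i^\vee-1\geq3$, and we
  apply Theorem~\ref{thm:extension} to the map of
  Proposition~\ref{prop:keller}. Letting the simple ideals act in disjoint
  sets of variables we obtain a realization of $\g$ of rank
  $\sum_i(h_i^\vee-1)$, and hence of every larger rank.
\end{proof}

\end{document}
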